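\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{tikz}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}} (Restated)\textbf{.}\ \itshape}{\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DontPrintSemicolon

\title{Almost-Linear Time Algorithms for Minimum Balancing\\ and Other Lexicographic Problems on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{minimum-balance problem} asks for a node potential on a weighted directed graph that maximizes the smallest reduced edge weight, then the second smallest, and so on. Its first stage is the minimum mean cycle problem, which can now be solved in near-linear time. For the whole problem, the best bound we know of is still the $O(mn+n^2\log n)$ of Young, Tarjan and Orlin from 1991, even if an inverse polynomial error is allowed.

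We give a deterministic algorithm that computes the optimal potential up to an additive error $\varepsilon$ with $m^{1+o(1)}\log(W/\varepsilon)$ operations, where $W$ is the largest absolute weight. The exact potential is obtained with $m^{1+o(1)}\log(2W/D)$ operations, where $D$ is the \emph{gap} between distinct optimal reduced weights. We follow the scheme of rounding and potential transformation that Chatterjee, Henzinger, Krinninger and Nanongkai used for energy games. Each rounded instance is handled by one sweep, in which a single barrier function pays for all stages of the lexicographic optimization. The method also gives almost-linear time, high-accuracy algorithms for absolutely minimal Lipschitz extensions, the nucleolus of assignment games, lexicographically optimal flows, and strict $\ell_\infty$ isotonic regression.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

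A railway planner wants passengers to make their connections. In the current timetable, a passenger changing from line $u$ to line $v$ has $w(u,v)$ minutes to spare. The planner may run each line $u$ earlier by $p(u)$ minutes, which changes this buffer to $w(u,v)+p(u)-p(v)$. Her first concern is to make the tightest buffer as large as possible. This usually fixes only a few lines, so she goes on to enlarge the tightest of the remaining buffers, and continues until no freedom is left. Is it much harder to find the whole timetable than to find the first bottleneck?

This is the \emph{minimum-balance problem}. Its input is a strongly connected directed graph $G=(V,E)$ with $n$ nodes, $m$ edges and integer weights $w_e\in\{-W,\dots,W\}$, where $W\geq1$. A potential $p\in\R^V$ gives the edge $e=(u,v)$ the \emph{level} $w_e+p(u)-p(v)$. We look for the \emph{leximin} potential, the one whose list of levels, sorted in increasing order, is lexicographically largest. It is unique up to an additive constant. Figure~\ref{fig:example} gives an example.

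\begin{figure}[h]
\centering
\begin{tikzpicture}[v/.style={circle,draw,minimum size=18pt,inner sep=0pt},l/.style={fill=gray!20,inner sep=2pt}]
\node[v] (a) at (0,0) {$a$}; \node[v] (b) at (3,0) {$b$}; \node[v] (c) at (1.5,1.8) {$c$};
\draw[->] (a) to[bend left=15] node[l]{0} (b);
\draw[->] (b) to[bend left=25] node[l]{4} (a);
\draw[->] (b) to node[l]{9} (c);
\draw[->] (c) to node[l]{3} (a);
\node[v] (d) at (6,0) {$a$}; \node[v] (e) at (9,0) {$b$}; \node[v] (f) at (7.5,1.8) {$c$};
\draw[->] (d) to[bend left=15] node[l]{2} (e);
\draw[->] (e) to[bend left=25] node[l]{2} (d);
\draw[->] (e) to node[l]{5} (f);
\draw[->] (f) to node[l]{5} (d);
\end{tikzpicture}
\caption{Weights (left) and their levels under the leximin potential $p(a)=0$, $p(b)=-2$, $p(c)=2$ (right). The cycle on $a$ and $b$ limits the smallest level to $2$. The triangle then has $10$ units left for its other two edges.}\label{fig:example}
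\end{figure}

We treat a more general problem. The differences $x_{(u,v)}=p(u)-p(v)$ form a vector $x\in\R^E$ called a \emph{tension}. An \emph{instance} consists of a graph $G$, a subspace $X\subseteq\R^E$, and an increasing bijection $\varphi_e\colon\R\to\R$ for every edge, where one of the following holds:
\begin{itemize}
\item \emph{(tension case)} $G$ is strongly connected and $X$ is its space of tensions;
\item \emph{(circulation case)} $G$ is connected and acyclic and $X$ is its space of circulations, with negative entries allowed.
\end{itemize}
The level of $e$ under $x\in X$ is $\varphi_e(x_e)$, and $x^*$ denotes the leximin vector of $X$. The instance is \emph{linear} if $\varphi_e(s)=(w_e+s)/t_e$, with weights as above and lengths $t_e\in\{1,\dots,T\}$. Minimum balancing is the linear tension case with $T=1$.

\paragraph{Related Work.}
Schneider and Schneider~\cite{SS91} solved the minimum-balance problem by contracting minimum mean cycles one after another. Young, Tarjan and Orlin~\cite{YTO91} merged these stages into one parametric shortest path computation that takes $O(mn+n^2\log n)$ time. The problem is used for clock scheduling in chip design~\cite{AKSV02}. After taking negated logarithms it is the cut version of $\ell_\infty$ matrix balancing. For the node version, Schulman and Sinclair~\cite{SS17} showed that a variant of Osborne's iteration converges in $\tilde O(n^3)$ steps. Orlin and V\'egh~\cite{OV21} compute a potential that is balanced up to a constant factor in $O(m\sqrt n\log n)$ time, and use it for shortest paths.

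Several other problems have the same lexicographic form.
\begin{itemize}
\item The \emph{absolutely minimal Lipschitz extension}, or lex-minimizer, extends values from some nodes of an undirected graph to all nodes so that the steepest slopes are lexicographically smallest. For unit lengths it is the value of Richman games and of tug-of-war~\cite{LLP99,PSSW09}. Kyng, Rao, Sachdeva and Spielman~\cite{KRSS15} use it for learning on graphs and compute it in expected time $\tilde O(mn)$.
\item The \emph{nucleolus of an assignment game} was computed in $O(n^4)$ time by Solymosi and Raghavan~\cite{SR94}. The reduction in Section~\ref{sec:direct}, combined with~\cite{YTO91}, gives $\tilde O(mn)$.
\item A \emph{lexicographically optimal flow} minimizes the largest congestion, then the second largest, and so on. If only the edges at the source count, one parametric maximum flow suffices~\cite{Meg74,GGT89}. If all edges count, the known algorithms solve a new flow problem for each bottleneck; see~\cite{GGFS02}, and~\cite{FM23} for integral flows.
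\item \emph{Strict $\ell_\infty$ isotonic regression}~\cite{Sto12} can be computed in expected time $O(mn)$~\cite{KRS15}.
\end{itemize}

A single stage of these problems is no longer expensive. Minimum mean cycles can be found in near-linear time~\cite{BNW22,BCF23} and minimum-cost flows in almost-linear time~\cite{CKL22,BCK23}. But there can be $\Omega(n)$ stages. One could instead give a convex objective such as $\sum_e\exp(-\varphi_e(x_e)/\delta)$ to the convex flow solver of~\cite{CKL22}. An edge whose level is $h$ above the minimum then contributes only a fraction $\exp(-h/\delta)$ of the objective, so the number of bits required grows linearly in $h/\delta$. To our knowledge, none of the five problems had a truly subquadratic algorithm on sparse graphs, even for polynomially bounded data and inverse polynomial error.

\paragraph{Our Contributions.}
We show that all stages together can be solved in almost-linear time. Throughout, $\norm{\cdot}$ is the maximum norm. An \emph{operation} is an arithmetic operation, a comparison of numbers, or a comparison of two levels $\varphi_e(s)$ and $\varphi_{e'}(s')$. All our algorithms are deterministic.

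\begin{theorem}\label{thm:main}
Given an instance, a bound $M\geq\norm{x^*}$ and $0<\varepsilon\leq M/2$, we can compute $x\in X$ with $\norm{x-x^*}\leq\varepsilon$ using $m^{1+o(1)}\log(M/\varepsilon)$ operations. For linear instances one can take $M=2mTW$.
\end{theorem}

In particular, for $\varepsilon\le 1/2$, the minimum-balance potential can be found up to $\varepsilon$ at every node with $m^{1+o(1)}\log(W/\varepsilon)$ operations. The exact potential can take $\Omega(n^2)$ bits to write down, even when $m$ and $W$ are $O(n)$ (Section~\ref{sec:size}). It can nevertheless be found with few arithmetic operations unless two different levels are extremely close. Define the \emph{gap} $D$ as the smallest difference between two distinct levels of $x^*$, or as $1$ if no such difference is below $1$. Exact ties do not affect $D$.

\begin{theorem}\label{thm:exact}
In the linear tension case we can compute $x^*$ exactly with $m^{1+o(1)}\log(2TW/D)$ operations, without knowing $D$.
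\end{theorem}

For minimum balancing we always have $D\geq 2^{-n}$. Thus Theorem~\ref{thm:exact} does not improve on~\cite{YTO91} for exact solutions in the worst case, but it is almost linear whenever $W/D$ is quasipolynomial. Theorem~\ref{thm:main} and the next theorem need no assumption on the gap.

\begin{theorem}\label{thm:apps}
On a connected graph with $m$ edges and integer data bounded by $U$, each of the following can be computed up to $\varepsilon\leq1/2$ in every coordinate with $m^{1+o(1)}\log(U/\varepsilon)$ operations: (a)~the absolutely minimal Lipschitz extension; (b)~the nucleolus of an assignment game; (c)~the lexicographically optimal flow, directed or undirected; (d)~the strict $\ell_\infty$ isotonic regression.
\end{theorem}

Our plan comes from the energy game algorithm of Chatterjee, Henzinger, Krinninger and Nanongkai~\cite{CHKN14}, which belongs to the tradition of scaling algorithms~\cite{Gab85}. Given a bound $M$ on the solution, they round the instance so that only a short list of values is admissible. They then raise lower bounds along this list, and use the result as a potential that halves $M$. A gap parameter, their \emph{penalty}, controls the cost of an exact answer.

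Two things are needed to make this plan work here. First, rounding errors must not multiply from one lexicographic stage to the next. We show in Lemma~\ref{lem:prox} that they do not. Second, we cannot afford to visit every entry of the list for every edge. We let each edge skip a number of entries proportional to its current slack, and we read the slacks off a barrier function.

Minimizing a barrier by minimum-ratio cycles goes back to Wallacher and Zimmermann~\cite{WZ92} and to Chen et al.~\cite{CKL22}. That one such function can pay for a whole monotone sequence of changes is the idea behind the partially dynamic flow algorithms of~\cite{BLS23,CKL24,BCK24}. The algorithm for strongly connected components in~\cite{CKL24} also takes a large flow on an edge as evidence of a cycle, as we do. We use the data structures of~\cite{CKL24,BCK24} as black boxes. The new part is the sweep that reduces lexicographic optimization to $m^{1+o(1)}$ calls to them.

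\section{Preliminaries}\label{sec:prelim}

The symbols used throughout are collected in Figure~\ref{fig:notation}.

\begin{figure}[h]
\centering
\fbox{\begin{tabular}{lp{10cm}}
$G=(V,E)$ & Directed multigraph without loops, with $n$ nodes and $m\geq2$ edges\\
$X$, $Y$ & The space of the instance and its orthogonal complement\\
$z(C)$ & Sum of the entries of $z\in\R^E$ over $C\subseteq E$\\
$\varphi_e(x_e)$ & Level of the edge $e$ under $x$\\
$x^*$, $M$ & The leximin vector and an upper bound on $\norm{x^*}$\\
$W$, $T$, $D$ & Weight bound, length bound and gap of a linear instance
\end{tabular}}
\caption{Notation.}\label{fig:notation}
\end{figure}

\paragraph{Tensions and Circulations.}
Let $Y=X^\perp$. Then $Y$ consists of the circulations in the tension case, and of the tensions in the circulation case. The following standard facts let us treat both cases at once.

\begin{lemma}\label{lem:facts}
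\begin{enumerate}
\item Every $z$ in $X$ or in $Y$ is a sum $\sum_{i=1}^k\alpha_iz^i$ with $k\leq m$ and $\alpha_i>0$. Here each $z^i$ is a nonzero $\{0,\pm1\}$-vector of the same space, and each nonzero entry of $z^i$ has the sign of the corresponding entry of $z$.
\item In $O(m)$ time we can find $y^0\in Y$ with $1\leq y^0_e\leq3m$ for all $e$.
\item Given $b\in\Z^E$, in $O(m)$ time we can find $\hat x\in X\cap\Z^E$ with $\norm{\hat x-x}\leq m\norm{b-x}$ for all $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Decompose a circulation into cycles, and a tension into the threshold cuts of its potential.

(2) If $G$ is strongly connected, fix an out-tree and an in-tree at a common root. For each edge $(u,v)$, send one unit from the root to $u$, across the edge, and back to the root. The loads lie between $1$ and $2m+1$, and subtree sums give all of them. If $G$ is acyclic, take the tension of a reverse topological numbering.

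(3) Fix a spanning tree. A tension can be prescribed freely on the tree edges, and a circulation on the other edges. Each remaining entry is then a signed sum of at most $m$ prescribed ones. Let $\hat x$ agree with $b$ on the prescribed entries, and apply this observation to $\hat x-x$.
\end{proof}

A \emph{block} is a nonempty set $C\subseteq E$ whose indicator vector lies in $Y$. The typical block is a directed cycle in the tension case and a directed cut in the circulation case. We have $x(C)=0$ for every $x\in X$ and every block $C$. By Lemma~\ref{lem:facts}, every nonnegative vector of $Y$ is a positive combination of at most $m$ indicator vectors of blocks, and every edge lies in a block.

\paragraph{Balanced Vectors.}
We work with a local description of $x^*$ and with a relaxation of it. The exact description is classical; see~\cite{SS91,RSS92}.

\begin{definition}
A vector $x\in X$ is \emph{balanced} if every edge lies in a block in which no edge has a higher level. For $a\geq0$ and $M\in[0,\infty]$, it is \emph{$(a,M)$-balanced} if every edge $e$ lies in a block $C$ such that each $e'\in C$ satisfies
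\[
x_{e'}-a\leq-M\qquad\text{or}\qquad\varphi_{e'}(x_{e'}-a)\leq\varphi_e(x_e+a).
\]
\end{definition}

The next lemma allows a set $H$ of \emph{hard} edges. A hard edge has a constraint $w_e+x_e\geq0$ in place of a level, and it is \emph{tight} if equality holds. We have $H=\emptyset$ until Section~\ref{sec:hard}.

\begin{lemma}\label{lem:block}
Let $x$ be leximin for the levels on $E\setminus H$ among the vectors of $X$ that satisfy the hard constraints. Then every $e\notin H$ lies in a block consisting of tight hard edges and of edges with level at most $\varphi_e(x_e)$.
\end{lemma}

\begin{proof}
Let $J$ be the set of all edges of these two kinds. Suppose that some $z\in X$ is nonnegative on $J$ and has $z_e>0$. Add a small positive multiple of $z$ to $x$. The hard constraints still hold, and the edges of $J\setminus H$ still have the lowest levels. None of these levels decreases and one increases, which contradicts the choice of $x$. By Farkas' lemma there is therefore a nonnegative $y\in Y$, supported on $J$, with $y_e>0$. One of the blocks in its decomposition contains $e$.
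\end{proof}

\begin{lemma}[Proximity]\label{lem:prox}
If $x'$ is balanced, $\norm{x'}\leq M$, and $x$ is $(a,M)$-balanced, then $\norm{x-x'}\leq ma$.
\end{lemma}

\begin{proof}
Suppose not, and decompose $x-x'$ by Lemma~\ref{lem:facts}(1). Some term $\alpha_iz^i$ has $\alpha_i>a$. Let $P$ and $N$ be the sets where $z^i$ equals $1$ and $-1$. Then
\[
x_e-a>x'_e\quad(e\in P),\qquad x_e+a<x'_e\quad(e\in N).
\]
Since $z^i(C)=0$, a block $C$ meets $P$ if and only if it meets $N$. In particular $N\neq\emptyset$.

Choose $e\in N$ with the lowest level under $x'$. The block that the $(a,M)$-balance of $x$ provides for $e$ contains some $e'\in P$. As $x_{e'}-a>x'_{e'}\geq-M$, the second alternative of the definition holds for $e'$. Hence
\[
\varphi_{e'}(x'_{e'})<\varphi_{e'}(x_{e'}-a)\leq\varphi_e(x_e+a)<\varphi_e(x'_e).
\]
Now take a block in which $e'$ has the highest level under $x'$. It contains an edge of $N$, and the level of that edge under $x'$ is below that of $e$. This contradicts the choice of $e$.
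\end{proof}

These lemmas justify the notation $x^*$. Consider the vectors of $X$ whose lowest level is at least that of the zero vector. Their entries are bounded from below, and hence also from above, because they sum to zero on blocks. So they form a compact set, and a leximin vector exists. It is balanced by Lemma~\ref{lem:block}. By Lemma~\ref{lem:prox} with $a=0$ and $M=\infty$, there is only one balanced vector.

\paragraph{Minimum-Ratio Cycles and Cuts.}
For \emph{gradients} $g\in\R^E$ and \emph{widths} $\ell\in\R_{>0}^E$, the \emph{ratio} of a nonzero $z\in Y$ is $\langle g,z\rangle/\sum_e\ell_e|z_e|$. A vector whose ratio is within a factor $m^{o(1)}$ of the minimum can be maintained deterministically under arbitrary edge updates, in amortized time $m^{o(1)}$. Chen, Kyng, Liu, Meierhans and Probst Gutenberg~\cite{CKL24} prove this for circulations, and van den Brand et al.~\cite{BCK24} for tensions. Both structures can implicitly add a multiple of this vector to a stored vector, and detect the entries that have changed noticeably. We use them in the following form.

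\begin{theorem}[\cite{CKL24,BCK24}]\label{thm:ds}
For every constant $c$ there are $\kappa=m^{-o(1)}$ with $\kappa\leq1$ and a deterministic data structure with the following properties, where $\eta=\kappa/20$. It stores $y\in Y$, $\ell\in[m^{-c},m^c]^E$ and $g\in[-m^c,m^c]^E$. Let $\bar y_e$ be the value of $y_e$ when $e$ was last updated or initialized, and call $\ell_e|y_e-\bar y_e|$ the \emph{drift} of $e$. The operations are:
\begin{itemize}
\item \textup{\textsc{Read}}$(e)$ returns $y_e$.
\item \textup{\textsc{Update}}$(e,\ell_e,g_e)$ sets the width and the gradient of $e$.
\item \textup{\textsc{Step}}$()$ either \emph{stalls} or \emph{moves}. It stalls only if
\[
\langle g,z\rangle\geq-\tfrac12\textstyle\sum_e\ell_e|z_e|\qquad\text{for all }z\in Y.
\]
If it moves, it adds to $y$ a vector $\Delta\in Y$ with $\sum_e\ell_e|\Delta_e|\leq\eta$ and $\langle g,\Delta\rangle\leq-\kappa\eta$. It then reports every edge with drift above $\eta$, and only edges with drift above $\eta/2$. Reported edges must be updated before the next step.
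\end{itemize}
Initialization and any $k\leq m^{O(1)}$ operations take $(m+k)\,m^{o(1)}$ time.
\end{theorem}

Only the conventions differ from the sources. Widths are called lengths in~\cite{CKL24} and capacities in~\cite{BCK24}. An update is a deletion followed by an insertion. For tensions, a change of $g_e$ is a change of the node gradient at the two ends of $e$. If the approximation factor is $\gamma$, we stall when the ratio found exceeds $-1/(2\gamma)$. Finally, we set the detection threshold to $\eta/2$ and use \textsc{Read} to discard detected edges whose drift is at most $\eta/2$.

\section{Sweep Algorithm with Integer Lower Bounds}\label{sec:sweep}

We first give an algorithm that looks at the level functions only at integers. Put
\[
a=18m^2,\qquad R=4ma=72m^3.
\]

\begin{proposition}\label{pro:sweep}
Given an instance with $\norm{x^*}\leq R$, we can compute $\hat x\in X\cap\Z^E$ with $\norm{\hat x-x^*}\leq R/2$ using $m^{1+o(1)}$ operations. Levels are compared only at integers of absolute value $m^{O(1)}$.
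\end{proposition}

The idea is progressive filling, as in the classical scheme for the nucleolus~\cite{MPS79}. We keep an integer lower bound $b_e$ on each $x_e$, initially $-R$. We raise these bounds in the order of their levels while the system $x\geq b$, $x\in X$ stays feasible. An edge is \emph{frozen} once it lies in a block that has almost no slack left.

To do this quickly, we keep a positive vector $y\in Y$ near the minimum of a barrier function. At such a point there is a feasible $x$ whose slack on each edge $e$ is roughly $1/y_e$. So $b_e$ can rise by a constant fraction of $1/y_e$ before we need to look at $e$ again. When we do look, the rise lowers the barrier function by a constant. As the function has a range of only $O(m\log m)$, an average edge is looked at rarely.

\subsection{The Algorithm}

\paragraph{Events.}
An \emph{event} is a pair $(e,k)$ of an edge and an integer $k>-R$. We order the events by $\varphi_e(k)$, break ties by a fixed order on the edges, and write $\prec$ for the resulting total order. The algorithm keeps a position $\Lambda$, which starts before all events and only moves forward. Every edge is initially \emph{active}. The lower bound of an active edge is
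\[
b_e=\max\bigl(\{-R\}\cup\{k:(e,k)\preceq\Lambda\}\bigr).
\]
Once $e$ is frozen, $b_e$ no longer changes. Neither the list of events nor the vector $b$ is stored.

\paragraph{Stored Values.}
Let $\beta=1/(3mR)$. For $s>0$ define
\[
h(s)=\frac{\beta}{s}-\ln s,\qquad\omega(s)=-h'(s)=\frac1s+\frac{\beta}{s^2}.
\]
The term $\beta/s$ serves only to keep all numbers polynomially bounded. To \emph{refresh} an edge $e$ means to do the following.
\begin{enumerate}
\item Store $\bar b_e\gets b_e$ and $\bar y_e\gets\textsc{Read}(e)$.
\item Round $\omega(\bar y_e)$ up to a number $\ell_e\leq(1+\eta)\,\omega(\bar y_e)$ with $O(\log m)$ bits.
\item Call $\textsc{Update}(e,\ell_e,g_e)$ with $g_e=-\bar b_e-\ell_e$.
\item If $e$ is active, set its \emph{deadline} to the event $(e,\bar b_e+\lceil\ell_e/4\rceil)$.
\end{enumerate}
The deadlines of the active edges are kept in a heap. We will see that $\Lambda$ never passes one of them. For an active edge, step~1 can therefore find $b_e$ by binary search between the old $\bar b_e$ and the old deadline. Algorithm~\ref{alg:sweep} is the complete procedure.

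\begin{algorithm}
\caption{\textsc{Sweep}}\label{alg:sweep}
\KwIn{An instance with $\norm{x^*}\leq R$}
\KwOut{$\hat x\in X\cap\Z^E$ with $\norm{\hat x-x^*}\leq R/2$}
$y\gets\beta y^0$, with $y^0$ from Lemma~\ref{lem:facts}(2)\;
Initialize the data structure and the heap with all edges refreshed\;
\While{some edge is active}{
  Call \textsc{Step}$()$\;
  \eIf{it moves}{
    Refresh all reported edges \tcp*[r]{move}
  }{
    Let $e$ be the active edge with the earliest deadline\;
    \eIf{$\ell_e>4$}{
      Set $\Lambda$ to the deadline of $e$ and refresh $e$ \tcp*[r]{advance}
    }{
      Freeze $e$ \tcp*[r]{freeze}
    }
  }
}
\KwRet{the vector $\hat x$ that Lemma~\ref{lem:facts}(3) gives for $\bar b$}\;
\end{algorithm}

\subsection{Proof of Proposition~\ref{pro:sweep}}

We begin with the meaning of a stall. The vector $x$ in the next lemma is used only in the analysis.

\begin{lemma}\label{lem:stall}
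If \textup{\textsc{Step}} stalls, there is $x\in X$ with $\ell_e/2\leq x_e-\bar b_e\leq3\ell_e/2$ for all $e$.
\end{lemma}

\begin{proof}
The inequalities describe the box $Q=\{q:|q_e+g_e|\leq\ell_e/2\text{ for all }e\}$. If $Q$ were disjoint from the subspace $X$, some $z\in X^\perp=Y$ would satisfy
\[
0<\min_{q\in Q}\langle q,z\rangle=-\langle g,z\rangle-\tfrac12\textstyle\sum_e\ell_e|z_e|.
\]
A stall excludes this.
\end{proof}

\paragraph{Invariants.}
We measure progress by
\[
\Phi=\sum_{e\in E}\bigl(-\bar b_ey_e+h(y_e)\bigr).
\]
Since $\bar b_e$ can only grow, a refresh does not increase $\Phi$ as long as $y$ is positive.

\begin{lemma}\label{lem:inv}
The following hold initially and after every iteration.
\begin{enumerate}
\item[(I1)] The deadline of every active edge comes strictly after $\Lambda$, and every frozen edge has $\bar b_e=b_e$. Consequently $\bar b_e\leq b_e<\bar b_e+\ell_e/4$ for all $e$.
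\item[(I2)] Every edge has $\bar y_e>0$ and drift at most $\eta$.
\item[(I3)] Every block $C$ has $b(C)\leq-1$.
\end{enumerate}
Each move and each advance decreases $\Phi$ by at least $\eta^2$, and a freeze leaves $\Phi$ unchanged.
\end{lemma}

\begin{proof}
A freshly refreshed edge satisfies (I1) and has drift zero. Initially $y>0$ and all $b_e$ equal $-R$, so the invariants hold. Since $\ell_e\geq1/\bar y_e$, invariant (I2) implies
\begin{equation}\label{eq:y}
(1-\eta)/\ell_e\leq y_e\leq(1+\eta)\,\bar y_e.
\end{equation}
We check the three kinds of iteration.

\emph{Move.} Every $s$ between $y_e$ and $y_e+\Delta_e$ satisfies $|s-\bar y_e|\leq2\eta/\ell_e\leq2\eta\bar y_e$. Thus $s>0$, and because $\eta\leq1/20$,
\[
1-5\eta\leq\frac{1}{(1+\eta)(1+2\eta)^2}\leq\frac{\omega(s)}{\ell_e}\leq\frac1{(1-2\eta)^2}\leq1+5\eta.
\]
So along the move, the partial derivative $-\bar b_e-\omega(s)$ of $\Phi$ is within $5\eta\ell_e$ of $g_e$. The change in $\Phi$ is at most
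\[
\langle g,\Delta\rangle+5\eta\textstyle\sum_e\ell_e|\Delta_e|\leq-\kappa\eta+5\eta^2=-15\eta^2.
\]
The refreshes restore (I2) and preserve (I1). The vector $b$ does not change.

\emph{Advance.} Let $x$ be given by Lemma~\ref{lem:stall}, and consider the moment after $\Lambda$ has moved and before $e$ is refreshed. All other deadlines are still after $\Lambda$, so $b_{e'}<\bar b_{e'}+\ell_{e'}/4$ for $e'\neq e$. Since $\ell_e>4$,
\[
b_e=\bar b_e+\lceil\ell_e/4\rceil<\bar b_e+\ell_e/2.
\]
Hence $b<x$ in every coordinate, and $b(C)<x(C)=0$ for every block $C$. As $b$ is integral, (I3) follows. The refresh restores (I1) and preserves (I2). It raises $\bar b_e$ by at least $\ell_e/4$, so by~\eqref{eq:y} it lowers $\Phi$ by at least $(1-\eta)/4\geq\eta^2$.

\emph{Freeze.} Here $\ell_e\leq4$, so (I1) and integrality give $b_e=\bar b_e$. Nothing else changes.
\end{proof}

\paragraph{Running Time.}
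Initially $\beta\leq y_e\leq1/R$, so $\Phi\leq m(2+\ln(1/\beta))=O(m\log m)$. For a lower bound, write $y$ as a combination of blocks $C_i$ with coefficients $\alpha_i>0$. By (I1) and (I3),
\[
-\langle\bar b,y\rangle\geq-\langle b,y\rangle=-\sum_i\alpha_ib(C_i)\geq\sum_i\alpha_i\geq\norm y.
\]
Also $\sum_e\ln y_e\leq m\ln\norm y\leq\norm y/2+m\ln(2m)$. Therefore
\begin{equation}\label{eq:lower}
\Phi\geq\frac{\norm y}{2}+\sum_e\frac{\beta}{y_e}-m\ln(2m).
\end{equation}
This holds whenever an edge is refreshed, too, since the argument uses only $y>0$, $\bar b\leq b$ and (I3).

As $\Phi$ never increases, \eqref{eq:lower} shows that $y_e$ and $\beta/y_e$ are always $O(m\log m)$. Moreover $-R\leq b_e\leq mR$, by (I3) applied to a block containing $e$. So all widths, inverse widths, gradients and deadlines are bounded by $m^c$ for an absolute constant $c$, and Theorem~\ref{thm:ds} applies.

By Lemma~\ref{lem:inv} and~\eqref{eq:lower}, there are $O(\eta^{-2}m\log m)=m^{1+o(1)}$ moves and advances. There are at most $m$ freezes, so the algorithm terminates. A move adds at most $\eta$ to the total drift, and refreshing a reported edge removes more than $\eta/2$ from it. Hence there are at most twice as many reports as moves. Each refresh or freeze takes $O(1)$ calls to the data structure and $O(\log m)$ other operations. The total is $m^{1+o(1)}$.

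\paragraph{Correctness.}
Let $b^e$ be the vector $b$ at the moment when $e$ is frozen.

\begin{lemma}\label{lem:freeze}
Every edge $e$ lies in a block $C_e$ with $b^e(C_e)\geq-a$.
\end{lemma}

\begin{proof}
Consider the iteration that freezes $e$. By~\eqref{eq:y} we have $y_e\geq(1-\eta)/4$. Decompose $y$ into at most $m$ blocks. One of them, $C_e$, contains $e$ and has coefficient at least $(1-\eta)/(4m)$. Using~\eqref{eq:y} again, every $e'\in C_e$ satisfies
\[
\bar y_{e'}\geq\frac{1-\eta}{4m(1+\eta)}\geq\frac1{5m}\geq\beta,
\qquad\text{and so}\qquad
\ell_{e'}\leq\frac{2(1+\eta)}{\bar y_{e'}}\leq12m.
\]
The step of this iteration stalled. With $x$ from Lemma~\ref{lem:stall} we get
\[
-b^e(C_e)\leq-\bar b(C_e)=\sum_{e'\in C_e}(x_{e'}-\bar b_{e'})\leq m\cdot18m=a.\qedhere
\]
\end{proof}

Now let $b$ be the final vector of lower bounds, which equals $\bar b$ because all edges are frozen. The last iteration stalled, so Lemma~\ref{lem:stall} gives $x\in X$ with $x\geq b$. Fix an edge $e$. Lower bounds only grow, so $x-b^e$ is nonnegative. Its sum over $C_e$ is $-b^e(C_e)\leq a$. Thus
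\begin{equation}\label{eq:tight}
x_{e'}-a\leq b^e_{e'}\qquad\text{for all }e'\in C_e.
\end{equation}
Taking $e'=e$, and noting that $b^e_e=b_e$, we obtain $\norm{x-b}\leq a$.

We claim that the blocks $C_e$ show $x$ to be $(a,R)$-balanced. Let $e'\in C_e$. If $b^e_{e'}=-R$, then \eqref{eq:tight} is the first alternative of the definition. Otherwise, when $e$ was frozen we had $(e',b^e_{e'})\preceq\Lambda\prec(e,b_e+1)$. Together with~\eqref{eq:tight} this gives
\[
\varphi_{e'}(x_{e'}-a)\leq\varphi_{e'}(b^e_{e'})\leq\varphi_e(b_e+1)\leq\varphi_e(x_e+a),
\]
which is the second alternative.

Lemma~\ref{lem:prox} now yields $\norm{x-x^*}\leq ma$, and Lemma~\ref{lem:facts}(3) yields $\norm{\hat x-x}\leq ma$. Hence $\norm{\hat x-x^*}\leq2ma=R/2$, and Proposition~\ref{pro:sweep} is proved.

\section{High Accuracy by Rounding and Potential Transformation}\label{sec:scaling}

\begin{restated}{thm:main}
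Given an instance, a bound $M\geq\norm{x^*}$ and $0<\varepsilon\leq M/2$, we can compute $x\in X$ with $\norm{x-x^*}\leq\varepsilon$ using $m^{1+o(1)}\log(M/\varepsilon)$ operations. For linear instances one can take $M=2mTW$.
\end{restated}

Here we apply the recursion of~\cite{CHKN14}. We admit only multiples of $B=M/R$ as lower bounds, so that one sweep finds $x^*$ up to $M/2$. We then move the origin to the approximation. In the minimum-balance problem, this replaces $w(u,v)$ by $w(u,v)+p(u)-p(v)$ for the potential $p$ just found. What remains is an instance of the same problem with the bound $M/2$.

\begin{lemma}\label{lem:transform}
Let $x\in X$ and $B>0$. The instance with the level functions $\psi_e(s)=\varphi_e(x_e+Bs)$ has the leximin vector $(x^*-x)/B$.
\end{lemma}

\begin{proof}
The map $z\mapsto x+Bz$ is a bijection of $X$, and the levels of $z$ in the new instance are those of $x+Bz$ in the old one.
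\end{proof}

\begin{algorithm}
\caption{\textsc{Balance}}\label{alg:balance}
\KwIn{An instance, a bound $M\geq\norm{x^*}$, and an accuracy $\varepsilon$}
$x\gets0$\;
\While{$M>\varepsilon$}{
  $B\gets M/R$\;
  $\hat x\gets$ \textsc{Sweep} for the level functions $s\mapsto\varphi_e(x_e+Bs)$\;
  $x\gets x+B\hat x$ and $M\gets M/2$\;
}
\KwRet{$x$}\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that Algorithm~\ref{alg:balance} maintains $x\in X$ and $\norm{x^*-x}\leq M$. If this holds before a round, then by Lemma~\ref{lem:transform} the instance passed to \textsc{Sweep} has a leximin vector of norm at most $M/B=R$. Proposition~\ref{pro:sweep} gives $\norm{x+B\hat x-x^*}\leq BR/2=M/2$, as required. There are $\lceil\log_2(M/\varepsilon)\rceil$ rounds, each with $m^{1+o(1)}$ operations.

In a linear instance, all levels of the zero vector are at least $-W$. The same is then true of $x^*$, so $x^*_e\geq-t_eW-w_e\geq-2TW$. Every edge lies in a block, on which $x^*$ sums to zero. Hence $\norm{x^*}\leq2mTW$.
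\end{proof}

After $i$ rounds, the entries of $x$ are integer multiples of $M/(2^iR)$, where $M$ is the initial bound. For linear instances, comparing two levels therefore involves only numbers with $O(\log(mTW/\varepsilon))$ bits. The data structure never sees the weights or the lengths. In the tension case we recover a potential from $x$ along a spanning tree. This multiplies the error by at most $n$, which we absorb by starting with $\varepsilon/n$.

\section{Exact Solution for Large Gaps}\label{sec:exact}

\begin{restated}{thm:exact}
In the linear tension case we can compute $x^*$ exactly with $m^{1+o(1)}\log(2TW/D)$ operations, without knowing $D$.
\end{restated}

Once the error is well below $D$, the approximation tells us which edges share a level in $x^*$. This information determines $x^*$. As in~\cite{CHKN14}, we deal with the unknown parameter by testing a candidate after every attempt.

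\begin{lemma}\label{lem:reconstruct}
There is a procedure that takes an ordered partition $E_1,\dots,E_k$ of $E$ and, after $O(m\log m)$ operations, either rejects or returns $x^*$. It does not reject if the $E_i$ are the classes of edges of equal level under $x^*$, in increasing order.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Run the rounds of Algorithm~\ref{alg:balance}, starting from $M=2mTW$. After each round, every level under $x$ is within the current $M$ of its value under $x^*$, because $t_e\geq1$. Sort the edges by their levels under $x$, and cut the list wherever two consecutive levels differ by more than $2M$. Give this partition to Lemma~\ref{lem:reconstruct}, and stop unless it rejects.

Suppose that $4M<D$. Edges of the same class then have approximate levels within $2M$ of each other. Edges of different classes appear in the correct order and differ by at least $D-2M>2M$. So the partition is correct, and we stop after $O(\log(mTW/D))$ rounds.
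\end{proof}

\subsection{Proof of Lemma~\ref{lem:reconstruct}}

We keep a potential $p$, initially zero, and a partition of $V$ into \emph{groups}, initially singletons. For $i=1,\dots,k$ we do the following.
\begin{enumerate}
\item Form the multigraph $G_i$ whose edges are $E_i$ and whose nodes are the groups that they touch. Reject if an edge joins two different strongly connected components of $G_i$.
\item Choose a simple directed cycle $Z$ of $G_i$, possibly a loop, and put
\[
\lambda_i=\frac{\sum_{e=(u,v)\in Z}\bigl(w_e+p(u)-p(v)\bigr)}{\sum_{e\in Z}t_e}.
\]
\item Go through the edges of $E_i$. If an edge joins two different current groups, shift $p$ on the smaller group so that the edge gets level $\lambda_i$, and merge the two groups.
\end{enumerate}
At the end we return the tension of $p$ if $\lambda_1\leq\dots\leq\lambda_k$ and every edge of every $E_i$ has level $\lambda_i$. Otherwise we reject. A node is in the smaller group at most $\log_2n$ times, and the other work in round $i$ is $O(|E_i|)$.

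By induction, after round $i$ every edge of $E_1\cup\dots\cup E_i$ lies inside a group, and these edges make each group strongly connected. So every edge of $E_i$ lies on a directed cycle within $E_1\cup\dots\cup E_i$. A returned vector is therefore balanced, and equals $x^*$.

Now let the partition be the correct one, and let $p^*$ be a potential for $x^*$. We show that $p-p^*$ stays constant on each group. Since $x^*$ is balanced, every edge of $E_i$ lies on a directed cycle within $E_1\cup\dots\cup E_i$. The edges of earlier classes lie inside groups, so step~1 does not reject. In step~2 the constants of the groups cancel around $Z$, so $\lambda_i$ is the true level of $E_i$. Each shift in step~3 therefore makes the constants of the two merged groups equal. At the end there is one group, and the final test succeeds.\qed

\subsection{The Size of the Exact Solution}\label{sec:size}

We prove the two remarks on minimum balancing made in the introduction. Let $T=1$ and run the above procedure on the correct partition. In a round that merges groups, we may choose $Z$ with $j\geq2$ edges. This round multiplies the common denominator of $p$ by at most $j\leq2^{j-1}$, and it performs at least $j-1$ merges. There are $n-1$ merges in all. So the levels have a common denominator of at most $2^{n-1}$, and $D\geq2^{-(n-1)}$.

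Such denominators do occur. Take the nodes $0,\dots,n-1$. For each $k\geq1$, add an edge $(k-1,k)$ of weight $k+1$ and an edge $(k,0)$ of weight $k$. Under $p(k)=1-2^{-k}$ both edges have level $k+1-2^{-k}$. This is the highest level on the cycle $0,1,\dots,k,0$, so $p$ is the leximin potential. Listing its values, or the levels, as fractions in binary takes $\Omega(n^2)$ bits.

\section{Applications}\label{sec:apps}

\begin{restated}{thm:apps}
On a connected graph with $m$ edges and integer data bounded by $U$, each of the following can be computed up to $\varepsilon\leq1/2$ in every coordinate with $m^{1+o(1)}\log(U/\varepsilon)$ operations: (a)~the absolutely minimal Lipschitz extension; (b)~the nucleolus of an assignment game; (c)~the lexicographically optimal flow, directed or undirected; (d)~the strict $\ell_\infty$ isotonic regression.
\end{restated}

The first two problems are linear tension instances, so Theorem~\ref{thm:exact} applies to them as well. The other two have hard constraints, which we replace by steep level functions. In all reductions we discard loops. Their levels are constant, and entries common to two lists do not affect which list is better in the leximin order.

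\subsection{Lipschitz Extensions and Assignment Games}\label{sec:direct}

\paragraph{Proof of (a).}
We are given an undirected graph with positive lengths $t_e$ and values $q(v)$ on a nonempty proper subset $S$ of the nodes. The absolutely minimal Lipschitz extension is the extension $\tilde q$ of $q$ whose slopes $|\tilde q(u)-\tilde q(v)|/t_{uv}$, sorted in decreasing order, are lexicographically smallest~\cite{KRSS15}.

Set $q=0$ outside $S$. Replace each edge by two opposite edges of the same length, and give $(u,v)$ the weight $q(u)-q(v)$. Then identify $S$ to a single node $r$. The resulting graph is strongly connected. Potentials with $p(r)=0$ correspond to the extensions $q+p$, and the levels are the slopes and their negatives. The lower half of the sorted levels lists the negated slopes, steepest first, and determines the upper half. So the leximin potential gives the desired extension, and Theorem~\ref{thm:main} applies.\qed

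\paragraph{Proof of (b).}
The players are the nodes of a bipartite graph with positive edge values $c_{ij}$. The worth of a coalition is the largest value of a matching inside it. Fix a matching $\mu$ of maximum value, which can be found in $m^{1+o(1)}\log(2U)$ time~\cite{BCK23}. Let $A$ be the affine space of payoff vectors $z$ with $z_i+z_j=c_{ij}$ for $ij\in\mu$ and $z_i=0$ for unmatched $i$. Consider the numbers
\begin{equation}\label{eq:excess}
z_i\quad(i\text{ a node}),\qquad z_i+z_j-c_{ij}\quad(ij\text{ an edge}).
\end{equation}
We use two known facts. The core is nonempty and consists of the $z\in A$ for which these numbers are nonnegative~\cite{SS71}. The nucleolus is the point of the core that is leximin for these numbers, because all other coalitions are inessential~\cite{Hub80,SR94}. It is then also leximin on all of $A$, since outside the core one of the numbers is negative.

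Create a node for each edge of $\mu$, and a root $r$. For a matched player $i$, let $[i]$ be the node of its matching edge and $c_i$ the value of that edge. For an unmatched player, let $[i]=r$ and $c_i=0$. The potentials with $p(r)=0$ parametrize $A$: a left player $i$ gets $z_i=p([i])$ and a right player $j$ gets $z_j=c_j-p([j])$. The numbers~\eqref{eq:excess} are then the levels of the edges $([i],r)$ of weight $0$, $(r,[j])$ of weight $c_j$, and $([i],[j])$ of weight $c_j-c_{ij}$. This graph is strongly connected through $r$, so we have a minimum-balance instance with $O(m)$ edges.\qed

\subsection{Flows and Isotonic Regression}\label{sec:hard}

\begin{lemma}\label{lem:hard}
Let $H$ and $x$ be as in Lemma~\ref{lem:block}, and let all levels of $x$ lie in $[-L,L]$. Suppose that every hard edge lies in a block with no other hard edge. For $\tau>0$, give each hard edge the level function $\varphi_e(s)=(w_e+s)/\tau$ in place of its constraint. Then the leximin vector $x^*$ of the resulting instance satisfies $\norm{x^*-x}\leq m\tau L$.
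\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prox} it suffices to show that $x$ is $(\tau L,\infty)$-balanced in the new instance. A hard edge $e$ has $\varphi_e(x_e+\tau L)\geq L$, so the block from the hypothesis works for it. For any other edge $e$, take the block from Lemma~\ref{lem:block}. Its hard edges $e'$ are tight, so $\varphi_{e'}(x_{e'}-\tau L)=-L\leq\varphi_e(x_e)$. Its other edges have level at most $\varphi_e(x_e)$.
\end{proof}

To approximate $x$ up to $\varepsilon\leq1/2$, we choose $\tau=\varepsilon/(2mL)$, where $m$ counts the edges of the instance, and apply Theorem~\ref{thm:main} with accuracy $\varepsilon/2$. Any $M\geq\norm x+1$ is a valid bound.

\paragraph{Proof of (c).}
We are given a directed network with positive capacities $t_e$ and node demands that some nonnegative flow meets. Among all such flows we want the flow $f^*$ whose congestions $f_e/t_e$, sorted in decreasing order, are lexicographically smallest. Its support is acyclic, since cancelling a cycle would be an improvement. Hence $\norm{f^*}\leq nU$. Routing the demands on a spanning tree, regardless of signs, gives a vector $f^0$ with $\norm{f^0}\leq nU$.

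Replace each edge $e=(u,v)$ by a new node $z_e$ and two edges $e^+=(u,z_e)$ and $e^-=(v,z_e)$. The new graph is acyclic. Its circulations satisfy $x_{e^-}=-x_{e^+}$, and they correspond to the vectors meeting the demands through $f_e=f^0_e+x_{e^+}$. Make $e^+$ hard, with the constraint $f^0_e+x_{e^+}\geq0$. Give $e^-$ the level function $(s-f^0_e)/t_e$, so that its level is $-f_e/t_e$. The set $\{e^+,e^-\}$ is a directed cut and hence a block. So Lemma~\ref{lem:hard} applies with $L=nU$ and $M=2nU+1$.

In an undirected network, flows may have either sign and the congestion is $|f_e|/t_e$. We then give $e^+$ the level function $(f^0_e+s)/t_e$ and use Theorem~\ref{thm:main} directly.\qed

\paragraph{Proof of (d).}
We are given a directed acyclic graph with node values $q(v)$ and positive node weights $c_v$. Among the vectors $p$ with $p(u)\leq p(v)$ for every edge $(u,v)$, we want the one whose errors $c_v|p(v)-q(v)|$, sorted in decreasing order, are lexicographically smallest. It lies in $[-U,U]^V$, since otherwise truncating it to this range would be an improvement.

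Add a root $r$ with $p(r)=0$. For each node $v$, add an edge $(v,r)$ with level function $c_v(s-q(v))$ and an edge $(r,v)$ with level function $c_v(s+q(v))$. The levels are the errors and their negatives, as in~(a). Replace each original edge $(u,v)$ by a hard edge $(v,u)$ of weight $0$. It forms a directed cycle with $(u,r)$ and $(r,v)$. So Lemma~\ref{lem:hard} applies with $L=2U^2$ and $M=2U+1$.\qed

\section{Conclusion}

Leximin tensions and circulations can be computed to high accuracy in almost-linear time, for arbitrary increasing level functions. Rounding and potential transformation reduce the task to sweeps over polynomially many integer lower bounds, and one barrier function pays for each sweep. For polynomially bounded data and inverse polynomial error, this determines the complexity of the five problems considered here up to a factor $m^{o(1)}$.

Three questions remain. The first is whether minimum balancing can be solved exactly with $m^{1+o(1)}$ arithmetic operations when the gap is exponentially small. The second is whether the factor $m^{o(1)}$ can be made polylogarithmic. In our algorithm, everything beyond logarithmic factors comes from Theorem~\ref{thm:ds}. The third concerns the integral flows of~\cite{FM23}. Our proof that leximin vectors are balanced uses arbitrarily small perturbations, so it does not apply to them.

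\begin{thebibliography}{KRSS15}
\small
\bibitem[AKSV02]{AKSV02} C.~Albrecht, B.~Korte, J.~Schietke, J.~Vygen. Maximum mean weight cycle in a digraph and minimizing cycle time of a logic chip. \emph{Discrete Applied Mathematics} 123, 2002.
\bibitem[BCF23]{BCF23} K.~Bringmann, A.~Cassis, N.~Fischer. Negative-weight single-source shortest paths in near-linear time: Now faster! \emph{FOCS} 2023.
\bibitem[BCK+23]{BCK23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS} 2023. arXiv:2309.16629.
\bibitem[BCK+24]{BCK24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, S.~Meierhans, M.~Probst Gutenberg, S.~Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow and more via duality. \emph{FOCS} 2024.
\bibitem[BLS23]{BLS23} J.~van den Brand, Y.~P.~Liu, A.~Sidford. Dynamic maxflow via dynamic interior point methods. \emph{STOC} 2023.
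\bibitem[BNW22]{BNW22} A.~Bernstein, D.~Nanongkai, C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS} 2022.
\bibitem[CHKN14]{CHKN14} K.~Chatterjee, M.~Henzinger, S.~Krinninger, D.~Nanongkai. Polynomial-time algorithms for energy games with special weight structures. \emph{Algorithmica} 70, 2014. arXiv:1604.08234.
\bibitem[CKL+22]{CKL22} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS} 2022; \emph{Journal of the ACM} 72, 2025.
\bibitem[CKL+24]{CKL24} L.~Chen, R.~Kyng, Y.~P.~Liu, S.~Meierhans, M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. \emph{STOC} 2024.
\bibitem[FM23]{FM23} A.~Frank, K.~Murota. Fair integral network flows. \emph{Mathematics of Operations Research} 48, 2023.
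\bibitem[Gab85]{Gab85} H.~N.~Gabow. Scaling algorithms for network problems. \emph{Journal of Computer and System Sciences} 31, 1985.
\bibitem[GGFS02]{GGFS02} L.~Georgiadis, P.~Georgatsos, K.~Floros, S.~Sartzetakis. Lexicographically optimal balanced networks. \emph{IEEE/ACM Transactions on Networking} 10, 2002.
\bibitem[GGT89]{GGT89} G.~Gallo, M.~D.~Grigoriadis, R.~E.~Tarjan. A fast parametric maximum flow algorithm and applications. \emph{SIAM Journal on Computing} 18, 1989.
\bibitem[Hub80]{Hub80} G.~Huberman. The nucleolus and the essential coalitions. In \emph{Analysis and Optimization of Systems}, Springer, 1980.
\bibitem[KRS15]{KRS15} R.~Kyng, A.~Rao, S.~Sachdeva. Fast, provable algorithms for isotonic regression in all $\ell_p$-norms. \emph{NIPS} 2015.
\bibitem[KRSS15]{KRSS15} R.~Kyng, A.~Rao, S.~Sachdeva, D.~A.~Spielman. Algorithms for Lipschitz learning on graphs. \emph{COLT} 2015.
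\bibitem[LLP+99]{LLP99} A.~J.~Lazarus, D.~E.~Loeb, J.~G.~Propp, W.~R.~Stromquist, D.~H.~Ullman. Combinatorial games under auction play. \emph{Games and Economic Behavior} 27, 1999.
\bibitem[Meg74]{Meg74} N.~Megiddo. Optimal flows in networks with multiple sources and sinks. \emph{Mathematical Programming} 7, 1974.
\bibitem[MPS79]{MPS79} M.~Maschler, B.~Peleg, L.~S.~Shapley. Geometric properties of the kernel, nucleolus, and related solution concepts. \emph{Mathematics of Operations Research} 4, 1979.
\bibitem[OV21]{OV21} J.~B.~Orlin, L.~A.~V\'egh. Directed shortest paths via approximate cost balancing. \emph{SODA} 2021.
\bibitem[PSSW09]{PSSW09} Y.~Peres, O.~Schramm, S.~Sheffield, D.~B.~Wilson. Tug-of-war and the infinity Laplacian. \emph{Journal of the American Mathematical Society} 22, 2009.
\bibitem[RSS92]{RSS92} U.~G.~Rothblum, H.~Schneider, M.~H.~Schneider. Characterizations of max-balanced flows. \emph{Discrete Applied Mathematics} 39, 1992.
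\bibitem[SR94]{SR94} T.~Solymosi, T.~E.~S.~Raghavan. An algorithm for finding the nucleolus of assignment games. \emph{International Journal of Game Theory} 23, 1994.
\bibitem[SS71]{SS71} L.~S.~Shapley, M.~Shubik. The assignment game I: The core. \emph{International Journal of Game Theory} 1, 1971.
\bibitem[SS91]{SS91} H.~Schneider, M.~H.~Schneider. Max-balancing weighted directed graphs and matrix scaling. \emph{Mathematics of Operations Research} 16, 1991.
\bibitem[SS17]{SS17} L.~J.~Schulman, A.~Sinclair. Analysis of a classical matrix preconditioning algorithm. \emph{Journal of the ACM} 64, 2017.
\bibitem[Sto12]{Sto12} Q.~F.~Stout. Strict $L_\infty$ isotonic regression. \emph{Journal of Optimization Theory and Applications} 152, 2012.
\bibitem[WZ92]{WZ92} C.~Wallacher, U.~Zimmermann. A combinatorial interior point method for network flow problems. \emph{Mathematical Programming} 56, 1992.
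\bibitem[YTO91]{YTO91} N.~E.~Young, R.~E.~Tarjan, J.~B.~Orlin. Faster parametric shortest path and minimum-balance algorithms. \emph{Networks} 21, 1991.
\end{thebibliography}

\end{document}
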